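\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\T}{\mathbb T}
\newcommand{\fA}{\mathfrak A}\newcommand{\fM}{\mathfrak M}
\newcommand{\cH}{\mathcal H}\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}\newcommand{\one}{\mathbf 1}\newcommand{\smin}{s_{\min}}
\DeclareMathOperator{\tr}{tr}

\title{Quantitative Invertibility of Polynomials in Random Matrices:\\ Exponential Bounds for Discrete Entries}
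\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a nonzero noncommutative polynomial, evaluated at independent $n\times n$ i.i.d.\ or Wigner matrices and their adjoints. The entries may be discrete and need only have finite variance. We prove that the least singular value of the resulting matrix is at most $\eta$ with probability $O(n^2\eta^c+e^{-cn})$. The only exception occurs when $n$ is odd and $P$ is singular at every input, as $X-X^T$ is. In particular, the exponential singularity bounds of Kahn, Koml\'os and Szemer\'edi (for $X$) and of Campos, Jenssen, Michelen and Sahasrabudhe (for symmetric $X$) hold for all polynomials.

For irreducible linear pencils our bound is linear in $\eta$. For such pencils in i.i.d.\ matrices without adjoints we obtain the optimal Rudelson--Vershynin bound $O(n\eta+e^{-cn})$.

The proof has two main parts. We show that kernel vectors of a random pencil have no arithmetic structure up to exponentially large scales. We then show that a discrete pencil consequently behaves as though one corner of it had a smooth distribution.
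\end{abstract}

\section{Introduction}

For a square matrix $A$, let $\smin(A)=\min_{\|x\|=1}\|Ax\|$. When $A$ is random, the quantitative invertibility problem is to bound $\Pr(\smin(A)\le\eta)$. Throughout, $n\times n$ matrices with independent entries are divided by $\sqrt n$.

For i.i.d.\ signs and $\eta=0$, Koml\'os \cite{Kom} showed that this probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that it is exponentially small. Tikhomirov \cite{Tik} found the exponential rate, and Hu, Song and Wu \cite{HSW} have recently obtained the asymptotics. For general $\eta$, Rudelson and Vershynin \cite{RV} proved the optimal bound
\begin{equation}\label{eq:RV}
\Pr(\smin(A)\le\eta)\le Cn\eta+Ce^{-cn}
\end{equation}
for real subgaussian entries. Rebrova and Tikhomirov \cite{RT} extended it to real entries of finite variance. For general complex entries, Jain \cite{Jain}, improving on Tao and Vu \cite{TV}, reached failure probabilities of order $\exp(-n^c)$, even after a shift of norm $\exp(n^c)$. That paper is our starting point. Like it, we look for estimates which fail with very small probability and which require only a variance.

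Even simple dependence between the entries makes the problem much harder. For symmetric sign matrices, the analogue of Koml\'os's theorem is due to Costello, Tao and Vu \cite{CTV}. An exponential bound came only much later, in work of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1}, who went on to prove \eqref{eq:RV} for symmetric subgaussian matrices \cite{CJMS2}. See \cite{LYY,OAI} for recent progress on the singularity of symmetric matrices.

\subsection{Polynomials in random matrices}

The natural class containing all these models consists of noncommutative polynomials in independent random matrices, such as $XY+YX$ or $XX^*-X^*X$. Their least singular values are the main obstacle in the study of their eigenvalues.

Cook, Guionnet and Husson \cite{CGH} proved a bound of the form $n^C\eta^c+e^{-cn}$ for quadratic polynomials in complex Ginibre matrices. Han \cite{Han1} treated every degree, for polynomials without adjoints and with nonzero constant term, and for entries with a bounded density. Adjoints and Wigner matrices were treated in \cite{CKMYZ} (for the GUE) and in \cite{Han2} (for bounded densities). For discrete entries, Nguyen and O'Rourke \cite{NO} obtained polynomially small failure probabilities for certain block matrices. Han \cite{Han1} asked whether the condition on the constant term can be removed, and whether Bernoulli entries can be allowed. We show that both are possible, with an exponentially small error.

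\subsection{Our results}

Let $\xi$ have finite variance, and be either real and nonconstant, or complex and not supported on a line. Its \emph{field} is $\R$ or $\C$ accordingly. An \emph{i.i.d.\ matrix} has independent copies of $\xi$ as its entries. A \emph{Wigner matrix} is Hermitian with independent entries on and above the diagonal. Those above the diagonal are copies of $\xi$, where $\E\xi\in\R$, and those on the diagonal are real and identically distributed with finite variance.

Let $N_1,\dots,N_r$ be independent $n\times n$ matrices of these two types. Their entry laws may differ, but do not depend on $n$. A tuple $(M_1,\dots,M_r)$ of $n\times n$ matrices is \emph{admissible} if $M_a$ has entries in the field of $N_a$ and is Hermitian whenever $N_a$ is a Wigner matrix. Fix an admissible tuple with $\|M_a\|\le K\sqrt n$, and put
\[
X_a=n^{-1/2}(M_a+N_a).
\]
Polynomials have complex coefficients and noncommuting variables $x_a,x_a^*$. We identify $x_a^*$ with $x_a$ when $N_a$ is a Wigner matrix.

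\begin{theorem}\label{thm:main}
Let $P$ be a polynomial, or a square matrix of polynomials. Suppose that either
\begin{enumerate}
\item[(i)] $P$ is invertible at some admissible tuple of $n\times n$ matrices, or
\item[(ii)] $P$ is a nonzero polynomial and $n$ is even.
\end{enumerate}
Then, for all $\eta\ge0$,
\[
\Pr\big(\smin(P(X))\le\eta\big)\le Cn^2\eta^c+Ce^{-cn},
\]
where $C,c>0$ depend only on $P$, $K$ and the entry laws.
\end{theorem}

Thus $P(X)$ is either singular for every input, or singular with exponentially small probability.

A \emph{pencil} is a square matrix of polynomials of degree at most one. A nonzero $d\times d$ pencil with coefficient matrices $A_0,A_1,\dots$ (including the constant term $A_0$) is \emph{irreducible} if $\dim\sum_iA_iV>\dim V$ for every subspace $0\ne V\subsetneq\C^d$. Irreducible pencils are the building blocks of all polynomials, and for them we prove more.

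\begin{theorem}\label{thm:pencil}
Let $P$ be an irreducible pencil, and let $\eta\ge0$.
\begin{enumerate}
\item[(a)] If condition (i) holds or $n$ is even, then $\Pr(\smin(P(X))\le\eta)\le Cn^2\eta+Ce^{-cn}$.
\item[(b)] If every $N_a$ is an i.i.d.\ matrix and $P$ contains no adjoints, then for all $n$,
\[
\Pr(\smin(P(X))\le\eta)\le Cn\eta+Ce^{-cn}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(1) The term $e^{-cn}$ is necessary. For sign matrices, all the $X_a$ and $X_a^*$ annihilate $(1,-1,0,\dots,0)$ with probability $e^{-O(n)}$. On this event $P(X)$ is singular whenever $P(0)=0$.

(2) Condition (i) holds if $P(0)$ is invertible. For i.i.d.\ matrices, it also holds for every nonzero polynomial without adjoints once $n>\deg P$. This follows from Amitsur's theorem \cite{Ami} that a polynomial which does not vanish identically on $n\times n$ matrices takes an invertible value. For instance, the commutator of two independent i.i.d.\ sign matrices is singular with probability at most $Ce^{-cn}$.

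(3) Theorem \ref{thm:main} contains the exponential bounds of \cite{KKS} and \cite{CJMS1}, and its proof uses neither. Part (b) of Theorem \ref{thm:pencil} is optimal already for $P=x$ and real Gaussian entries. With $P=x-z$ it gives \eqref{eq:RV} for the general complex entries considered in \cite{Jain}.

(4) We do not treat the very large shifts allowed in \cite{Jain}, for which the bound must depend on the shift \cite{TV}. We also expect that $n^2$ can be replaced by $n$ in part (a). This is known for one symmetric subgaussian matrix \cite{CJMS2}, but we do not prove it in general.
\end{remark}

\noindent\textbf{Discussion: }As in \cite{Han1}, we first pass to irreducible pencils. Operator scaling then turns each of them into a real symmetric matrix $L$ with $n\times n$ blocks of fixed size. The determinant of $L$ is a polynomial of high degree in any one block row, so Littlewood--Offord estimates do not apply to it directly. However, the Schur complement of $L$ at a corner is only quadratic in the corresponding rows. Decoupling bounds its Fourier transform in terms of vectors which solve all but a bounded number of the equations $Lv=0$. If these vectors have no arithmetic structure, the Fourier transform is exponentially small over a wide range of frequencies. We may then add smooth noise to the corner at exponentially small cost. A deterministic lemma shows that such noise is enough to make $L$ invertible.

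\subsection{The arithmetic structure of kernel vectors}

The absence of structure is the content of Theorem \ref{thm:structure}, which may be of independent interest. It extends to pencils the bound on the least common denominator from \cite{RV} and a form of the no-gaps delocalization of \cite{RV2}.

Following \cite{CJMS1}, we compare $L$ with a lazy matrix having one rectangular block $H$. The central difficulty in \cite{CJMS1} is to show that two events are negatively correlated: that $H$ nearly annihilates a given vector, and that $H$ is nearly rank deficient. We handle it by writing $H=H_1+H_2+H_3$ with independent summands. Since $HH^T$ is quadratic, an atypical value of it is already visible in some \emph{pair} of summands. The third summand remains available for the small ball estimate. This allows a direct first moment calculation.

\medskip
\noindent\textbf{Organization: }Section \ref{sec:prelim} contains standard estimates. Section \ref{sec:reduction} reduces the problem to balanced pencils. Section \ref{sec:proof} proves the main results assuming Theorem \ref{thm:structure}, which is proved in Section \ref{sec:structure}.

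\medskip
\noindent\textbf{Notation: }The letters $C,c$ denote positive constants independent of $n$, and $n$ is assumed large. We write $\chi(t)=\exp(2\pi it)$, and $\|t\|_\T$ for the distance from $t$ to $\Z$. For matrices of bounded size, $\langle x,y\rangle=\tr x^Ty$ and $|x|^2=\langle x,x\rangle$. A vector $v=(v_1,\dots,v_n)$ of such matrices has norm $\|v\|=(\sum|v_j|^2)^{1/2}$, and $va$ means $(v_ja)_j$. For an operator, $\|\cdot\|$ is the operator norm. If $J\subset[n]$, then $E^J\subset E^n$ denotes the vectors supported on $J$. Eigenvalues $\lambda_j$ are listed in decreasing order. A \emph{likely} event is one of probability at least $1-Ce^{-cn}$.

\section{Preliminaries}\label{sec:prelim}

We work with the following real model. Fix $K\ge1$, signs $\omega_0=1$ and $\omega_1,\dots,\omega_g\in\{\pm1\}$, and a centered random vector $\zeta\in\R^g$ with finite invertible covariance.

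\begin{definition}
An \emph{ensemble} is a tuple of real $n\times n$ matrices
\[
Y_i=n^{-1/2}(\mu_i\one\one^T+M_i+N_i),\qquad 1\le i\le g,
\]
in which each of the three summands $Z$ satisfies $Z^T=\omega_iZ$. The first two summands are deterministic, with $|\mu_i|\le K$ and $\|M_i\|\le K\sqrt n$. The vectors $\zeta_{jk}=(N_i(j,k))_{i\le g}$, $j\le k$, are independent and centered. They have the law of $\zeta$ for $j<k$, and $\E|\zeta_{jj}|^2\le K$.
\end{definition}

For $j>k$, the vector $\zeta_{jk}$ has the law of $(\omega_i\zeta_i)_i$. Everything we prove about $\zeta$ applies to this law too, and we call a vector with either law a \emph{copy} of $\zeta$.

Write $\phi_Z(t)=\E\chi(\langle Z,t\rangle)$. Let $\bar\zeta$ be the difference of two independent vectors with the law of $\zeta$. Choose $T_0$ so that $\bar\zeta1_{|\bar\zeta|\le T_0}$ has invertible covariance. The \emph{lazy version} $h$ of $\zeta$ equals this vector with probability $1/6$, and is zero otherwise. Since $1-\phi_h\le(1-|\phi_\zeta|^2)/6$, we have $|\phi_\zeta|\le(1+|\phi_\zeta|^2)/2\le1-3(1-\phi_h)$. Hence
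\begin{equation}\label{eq:lazy}
|\phi_\zeta(t)|\le\phi_h(t)^3,\qquad 0\le\phi_h(t)\le\exp\big(-8\,\E\|\langle h,t\rangle\|_\T^2\big).
\end{equation}
We also use Esseen's inequality \cite{Ess}: for a random vector $Z\in\R^q$ and any fixed $c>0$,
\begin{equation}\label{eq:esseen}
\sup_z\Pr(|Z-z|\le t)\le Ct^q\int_{|\theta|\le c/t}|\phi_Z(\theta)|\,d\theta .
\end{equation}

\begin{lemma}\label{lem:smallball}
Let $Z=\sum_s\Phi_s\zeta_s$, where the $\zeta_s$ are independent copies of $\zeta$ and the $\Phi_s:\R^g\to\R^q$ are linear maps. Put $\Sigma=\sum_s\Phi_s\Phi_s^T$.
\begin{enumerate}
\item[(a)] If $\Sigma\ne0$, then $\sup_z\Pr(|Z-z|\le c\sqrt{\tr\Sigma})\le1-c$.
\item[(b)] If $\|\Phi_s\|\le t$ for all $s$, then $\sup_z\Pr(|Z-z|\le t)\le C\det(I+\Sigma/t^2)^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:lazy}, $|\phi_Z(\theta)|\le\exp(-c\langle\theta,\Sigma\theta\rangle)$ whenever $|\theta|\max_s\|\Phi_s\|\le c$. This and \eqref{eq:esseen} give (b). For (a), normalize $\tr\Sigma=1$. Then $|\phi_Z(\theta)|\le1-c$ for some $|\theta|\le1$, whereas $|\phi_Z(\theta)|\ge1-2\pi t-2\Pr(|Z-z|>t)$ for all $t$ and $z$.
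\end{proof}

The next lemma replaces a bound on the operator norm.

\begin{lemma}\label{lem:weak}
For every $\beta\in(0,1)$ there is $T\ge1/\beta$ such that the following event is likely. For all $i$ and all $y\in\R^n$, at most $\beta n$ coordinates of $(M_i+N_i)y$ exceed $T\|y\|$ in absolute value.
\end{lemma}
\begin{proof}
Markov's inequality handles $M_i$. Split $N_i$ into two triangular matrices. Each has independent rows $R_j$ with $\E\langle R_j,y\rangle^2\le C\|y\|^2$. Let $Z=\sup_{\|y\|\le1}\sum_j\min(|\langle R_j,y\rangle|,T)$. Symmetrization and contraction \cite{LT} give
\[
\E Z\le Cn+4\,\E\Big\|\sum_j\pm R_j\Big\|\le C_0n,
\]
with $C_0$ independent of $T$. By the bounded differences inequality, $Z\le2C_0n$ is likely. On this event, for every unit vector $y$, at most $2C_0n/T$ rows have $|\langle R_j,y\rangle|\ge T$.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $q\ne0$ be a real polynomial of degree at most $D$ on $\R^m$, and let $\psi$ be a Schwartz function. Then, with $C=C(m,D,\psi)$,
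\[
\int_{|q|\le\epsilon|\nabla q|}|\psi|\le C\epsilon,\qquad\int_{|q|\le\epsilon\sup_{|x|\le1}|q(x)|}|\psi|\le C\epsilon^{1/D}.
\]
\end{lemma}
\begin{proof}
In one variable, $|q|\le\epsilon|q'|$ forces the argument to lie within $D\epsilon$ of a complex root. Apply this on lines parallel to the axes, using $|\psi(x)|\le C\prod(1+x_i^2)^{-1}$. The second bound follows from the Remez inequality \cite{BG}: on any ball $B$, the set where $|q|\le\epsilon\sup_B|q|$ has relative volume at most $4m\epsilon^{1/D}$.
\end{proof}

\section{Reduction to balanced pencils}\label{sec:reduction}

\begin{definition}
Real $d\times d$ matrices $A_0,\dots,A_g$ are \emph{balanced} if
\[
A_i^T=\omega_iA_i,\qquad\sum_{i=0}^gA_i^TA_i=I,\qquad\text{and}\qquad\sum_{i=1}^gA_i^TA_i\ \text{ is invertible.}
\]
Let $\fA$ be the real span of the products of an even number of $A_0,\dots,A_g$, and let $\fM$ be the span of the products of an odd number. Let $\cH_n$ be the space of symmetric $dn\times dn$ matrices all of whose $d\times d$ blocks lie in $\fM$.
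\end{definition}

Both $\fA$ and $\fM$ are closed under transposition, and $I\in\fA$. For $t\in\R^g$ write $A(t)=\sum_{i\ge1}t_iA_i$. Given an ensemble, the \emph{balanced pencil}
\[
L=A_0\otimes I+\sum_{i\ge1}A_i\otimes Y_i
\]
lies in $\cH_n$. Its blocks are $L_{jk}=\E L_{jk}+n^{-1/2}A(\zeta_{jk})$, and $\E\|L\|^2\le Cn$. It maps $\fA^n$ to $\fM^n$ and $\fM^n$ to $\fA^n$, and it commutes with right multiplication.

\begin{theorem}\label{thm:balanced}
If $\cH_n$ contains an invertible matrix, then $\Pr(\smin(L)\le\eta)\le Cn^2\eta+Ce^{-cn}$ for all $\eta\ge0$.
\end{theorem}

We first record some algebra. For a subspace $V$ of $\R^d$ or of $\fA$, put $V^+=\sum_{i\ge0}A_iV$.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item[(a)] We have $\dim V^+\ge\dim V$. The inequality is strict if $0\ne V\subset\fA$ and the trace vanishes on $V$.
\item[(b)] The space $\fM$ contains an orthogonal matrix $O$, and so $\fM=O\fA$.
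\item[(c)] The space $\cH_n$ contains an invertible matrix for every even $n$. If $n$ is large and $\cH_n$ contains one, then so does $\cH_{n-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\Pi,\Pi^+$ be the orthogonal projections onto $V,V^+$. Since $\sum A_i^TA_i=\sum A_iA_i^T=I$,
\[
\dim V=\sum_i\|\Pi^+A_i\Pi\|_{\rm HS}^2\le\sum_i\|\Pi^+A_i\|_{\rm HS}^2=\dim V^+ .
\]
Equality forces $A_i^TV^+\subset V$ for all $i$, and hence $\fA V\subset V$. If in addition $0\ne x\in V\subset\fA$, then $x^Tx$ lies in $V$ and has positive trace.

(b) Let $x\in\fM$ have maximal rank, and let $U=\ker x$. For $y\in\fM$ we have $yU\subset\operatorname{im}x$, since otherwise $x+ty$ has larger rank for small $t\ne0$. Let $V$ and $W$ be the spans of $\fA U$ and $\fM U$. Then $W\subset\operatorname{im}x$, and $\dim V\le\dim W$ by (a). The pseudoinverse of $x$ is a polynomial in $x^Tx$ times $x^T$, so it lies in $\fM$. It maps $W$ injectively into $V\cap U^\perp$. Thus $\dim V\ge\dim W+\dim U$, and $U=0$. Take $O=x(x^Tx)^{-1/2}$.

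(c) The space $\cH_2$ contains $\left(\begin{smallmatrix}0&O\\O^T&0\end{smallmatrix}\right)$. So the set of $n$ in question contains $2$ and is closed under adding $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}(a), assuming Theorem \ref{thm:balanced}]
Split each $X_a$ into its real and imaginary parts, and split these into symmetric and skew-symmetric parts. Discard the parts which vanish on all admissible tuples. What remains is an ensemble, with a larger $K$. The variables $x_a,x_a^*$ become linearly independent linear forms in new variables $y_1,\dots,y_g$. This substitution keeps nonzero polynomials nonzero and preserves the span of the coefficients of a pencil.

So let $P=A_0+\sum A_iy_i$ be irreducible of size $d$. We may assume that it is not constant. Then $A_1,\dots,A_g$ have no common null vector, and their ranges span $\C^d$. Indeed, this is clear for $d=1$. For $d>1$, a common null vector spans a line which violates irreducibility. If the ranges lie in a hyperplane $U$, then a $(d-1)$-dimensional subspace of $A_0^{-1}U$ violates it.

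We now use Gurvits's operator scaling \cite{Gur}. For $\rho>0$ let $\cT(\rho)=\sum_{i\ge0}A_i\rho A_i^*$. Irreducibility and compactness of the Grassmannians give $\lambda_{j+1}(\cT\rho)\ge c\lambda_j(\rho)$ for $j<d$. Also $\lambda_1(\cT\rho)\ge c\lambda_1(\rho)$. So the scale invariant ratio $\det\cT(\rho)/\det\rho$ is at least $c\lambda_1(\rho)/\lambda_d(\rho)$, and it attains its minimum. At a minimizer, $\sum A_i^*\cT(\rho)^{-1}A_i=\rho^{-1}$. Replace $A_i$ by $\cT(\rho)^{-1/2}A_i\rho^{1/2}$. This changes $\smin$ by a bounded factor and gives $\sum A_i^*A_i=\sum A_iA_i^*=I$.

Finally, regard each $A_i$ as a real $2d\times2d$ matrix and replace it by
\begin{equation}\label{eq:double}
\begin{pmatrix}0&A_i\\ \omega_iA_i^T&0\end{pmatrix}.
\end{equation}
These matrices are balanced, and $\smin$ is unchanged. If (i) holds, evaluation at the given tuple yields an invertible element of $\cH_n$. If $n$ is even, Lemma \ref{lem:algebra}(c) yields one. Now apply Theorem \ref{thm:balanced}.
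\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pass to the variables $y_i$. In either case $P$ is invertible at some tuple of complex matrices; in case (ii) this is Amitsur's theorem. Following Higman \cite{Hig}, repeatedly write an entry $a+bc$ as the Schur complement of $1$ in $\left(\begin{smallmatrix}a&b\\-c&1\end{smallmatrix}\right)$. This produces a pencil $Q$ such that, at every tuple, $\det Q=\det P$ and $P^{-1}$ is a submatrix of $Q^{-1}$.

Since $Q$ takes an invertible value, its coefficients satisfy $\dim\sum_iA_iV\ge\dim V$ for all $V$. A proper nonzero $V$ giving equality makes $Q$ block triangular, with square diagonal blocks, after constant changes of basis. By iteration we may assume that $Q$ is block triangular with irreducible diagonal blocks $Q_1,\dots,Q_b$. Each block is invertible wherever $P$ is, so the preceding proof applies to it.

If $t\ge1$ bounds $\|Q\|$ and all the $\|Q_a^{-1}\|$, then $\|Q^{-1}\|\le Ct^{2b}$. Therefore
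\[
\Pr\big(\smin(P(X))<ct^{-2b}\big)\le Cn/t^2+Cn^2/t+Ce^{-cn}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:balanced} and \ref{thm:pencil}(b)}\label{sec:proof}

From now on $L$ is a balanced pencil.

\subsection{Rich and poor vectors}

Let $\tau\le1/100$, $\delta$ and $\alpha$ be positive constants, to be chosen in Section \ref{sec:structure}. Put $\nu=\sqrt{\tau/(4d)}$.

\begin{definition}
A vector $v\in\fA^n$ is \emph{spread} if $|\tr v_j|\le\delta\|v\|/\sqrt n$ for fewer than $\tau n$ indices $j$. It is \emph{rich} if $\|v\|\ge\nu\sqrt n$ and $\|\tr v_j\|_\T\le\alpha$ for at least $\tau n$ indices $j$. Otherwise it is \emph{poor}.
\end{definition}

If $v$ is spread and poor, and $|I|\ge3\tau n$, then
\begin{equation}\label{eq:poor}
\sum_{j\in I}\|\tr v_j\|_\T^2\ge\tau\min(\delta^2\|v\|^2,\alpha^2n).
\end{equation}
This is immediate if $\|v\|\ge\nu\sqrt n$. Otherwise at most $\tau n$ indices have $|\tr v_j|>1/2$, and we use that $v$ is spread.

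\begin{theorem}\label{thm:structure}
The constants $\tau,\delta,\alpha$ can be chosen so that for every $k$ there is $\gamma>0$ with the following property. Let $\cB\subset\fM^n$ be a fixed subspace of dimension at most $k$. Then it is likely that every nonzero $v\in\fA^n$ with $Lv\in\cB$ is spread, and is poor if $\|v\|\le e^{\gamma n}$. The constants do not depend on $\cB$.
\end{theorem}

\begin{corollary}\label{cor:fourier}
For every $k$ there is $\gamma>0$ such that the following event is likely for any fixed subspace $\cB\subset\fA^n$ of dimension at most $k$. If $u\in\fM^n$, $Lu\in\cB$, $\|u\|\le e^{\gamma n}$ and $|I|\ge n/5$, then
\begin{equation}\label{eq:fourier}
\Big|\E\,\chi\Big(\sum_{j\in I}\tr\big(u_jA(\zeta_j)\big)\Big)\Big|\le\exp\big(-c\min(\|u\|^2,n)\big).
\end{equation}
Here the expectation is over independent copies $\zeta_j$ of $\zeta$, with $u$ fixed.
\end{corollary}
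\begin{proof}
Apply Theorem \ref{thm:structure} to the span of $\cB\fM$, and decrease $\gamma$. Then \eqref{eq:poor} holds for $v=uA(h)$, for every value of the lazy vector $h$. Since $\sum_{i\ge1}A_iA_i^T$ is invertible, $\E\|uA(h)\|^2\ge c\|u\|^2$. As $h$ is bounded,
\begin{equation}\label{eq:nondeg}
\Pr\big(\|uA(h)\|\ge c\|u\|\big)\ge c .
\end{equation}
Now use \eqref{eq:lazy}.
\end{proof}

All subspaces used below have dimension bounded in terms of $d$, so we fix one value of $\gamma$.

\subsection{Eliminating vectors which vanish at two indices}

\begin{lemma}\label{lem:tall}
Fix $\gamma_1>0$. Let $J_0,J\subset[n]$ be disjoint, with $|J_0|\le2$ and $|J|=2$. It is likely that every $x\in(\R^d)^n$ which vanishes on $J_0\cup J$ satisfies $\|(Lx)_{J_0^c}\|\ge e^{-\gamma_1n}\|x\|$.
\end{lemma}
\begin{proof}
We may assume that $\gamma_1$ is small. Put $\eta=e^{-\gamma_1n}$. Write $I\in\fA$ as a sum of minimal orthogonal projections $f\in\fA$. By minimality, every symmetric element of $f\fA f$ is a multiple of $f$.

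Suppose that the conclusion fails, and let $T$ be the relevant submatrix of $L$. The spectral projection of $T^TT$ onto $[0,\eta^2]$ is nonzero, and its blocks lie in $\fA$. Multiply a nonzero block column of it by a suitable $f$. This gives a unit vector $v\in(\fA f)^n$ which vanishes on $J_0\cup J$ and has $\|(Lv)_{J_0^c}\|\le\eta$. Some index $s$ has $|v_s|\ge n^{-1/2}$. At the cost of a factor $dn$, we fix $s$ and $f$.

Let $q=\dim\fA f=\dim\fM f$. The space
\[
\{u\in(\fM f)^n:\ u=0\text{ on }J_0\cup\{s\},\ \ Lu=0\text{ outside }J_0\cup J\cup\{s\}\}
\]
has dimension at least $2q$, and does not depend on the $s$th block row and column. Condition on all other entries, and choose a subspace $U$ of dimension $2q$. For $y\in\fA f$, define a linear functional on $U$ by $Z_y(u)=\langle(Lu)_s,y\rangle$. Since $Z_{v_s}(u)=\langle Lu,v\rangle=\langle u,Lv\rangle$, some unit vector $y$ has $\|Z_y\|\le\eta\sqrt n$.

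Now fix a unit vector $y$. The random part of $Z_y(u)$ is $n^{-1/2}\sum_j\tr(u_jy^TA(\zeta_{sj}))$. Since $y^Ty=f/\tr f$, we have $\|uy^T\|^2=\|u\|^2/\tr f$. By Corollary \ref{cor:fourier} with $\cB=\fA^{J_0\cup J\cup\{s\}}$, it is likely that \eqref{eq:fourier} holds for all vectors in $U\fA$ of norm at most $e^{\gamma n}$. This property depends only on $U$. When it holds, \eqref{eq:esseen} gives
\[
\Pr(\|Z_y\|\le2\eta\sqrt n)\le C(n\eta)^{2q}+Ce^{-cn},
\]
with $c$ independent of $\gamma_1$. The event $\|L\|\le\eta^{-1/2}$ is likely, and on it we may take $y$ from an $\eta^{3/2}$-net of size $C\eta^{-3q/2}$. A union bound finishes the proof.
\end{proof}

\subsection{Repairing a matrix in one corner}

The next lemma is deterministic. It is the only place where we need an invertible element of $\cH_n$.

\begin{lemma}\label{lem:corner}
Suppose that $\cH_n$ contains an invertible matrix. Let $L\in\cH_n$, $J\subset[n]$ and $\Lambda\ge2$. Assume that $\|L\|\le\Lambda$, and that $\|Lx\|\ge\|x\|/\Lambda$ whenever $x$ vanishes on $J$. Then there is $\Gamma\in\cH_n$, supported on $J\times J$, with $\|\Gamma\|\le1$ and $\smin(L+\Gamma)\ge\Lambda^{-C}$. Here $C$ is absolute.
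\end{lemma}
\begin{proof}
Let $\Pi$ be the coordinate projection onto $J$. The hypotheses give $\|x\|\le2\Lambda^2(\|Lx\|+\|\Pi x\|)$ for all $x$. So $Q=(L^2+\Pi)^{-1}$ has norm at most $8\Lambda^4$. Put $X=QL^2$ and $X'=Q\Pi$, so that $X+X'=I$. For $E\in\cH_n$ define
\[
\Gamma=X'^TEX',\qquad Z=LQE(\tfrac12X+X').
\]
Then $\Gamma\in\cH_n$ is supported on $J\times J$, and the blocks of $Z$ lie in $\fA$. Both have norm at most $\Lambda^C\|E\|$. Moreover $LZ+Z^TL+\Gamma=(X+X')^TE(X+X')=E$. Hence
\[
\Phi(E)=(I+Z)^T(L+\Gamma)(I+Z)-L
\]
maps $\cH_n$ to itself, and $\|\Phi(E)-E\|\le\Lambda^C\|E\|^2$ for $\|E\|\le1$.

Let $\varrho=\Lambda^{-C'}$ with $C'$ large, and let $E_0\in\cH_n$ have norm at most $\varrho$. The map $E\mapsto E_0+E-\Phi(E)$ preserves the ball of radius $2\varrho$. By Brouwer's theorem,
\[
L+E_0=(I+Z)^T(L+\Gamma)(I+Z)\quad\text{with}\quad\|Z\|,\|\Gamma\|\le1.
\]
Invertible matrices are dense in $\cH_n$, so we can choose one, $L_1$, within $\varrho/2$ of $L$. Define $E_0$ by $L+E_0=L_1+\frac\varrho2L_1(L_1^2)^{-1/2}$. This matrix lies in $\cH_n$ and has least singular value at least $\varrho/2$. Therefore $\smin(L+\Gamma)\ge\varrho/8$.
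\end{proof}

\subsection{Smoothness of the Schur complement}

Fix disjoint sets $J,J'\subset[n]$ of size two. With respect to $[n]=J^c\cup J$, write
\[
L=\begin{pmatrix}L'&B\\B^T&D\end{pmatrix}.
\]
Let $E$ be the inclusion of the coordinates in $J'$ into those in $J^c$. Let $\Delta\in\cH_2$ be a function of $L'$. Put
\[
G=(L'+E\Delta E^T)^{-1},\qquad S=D-B^TGB\in\cH_2 .
\]

\begin{lemma}\label{lem:decouple}
Let $\cG$ be an event, determined by $L'$, on which $G$ exists and $\|G\|\le e^{\gamma n/4}$. If $\Theta\in\cH_2$ and $n\le|\Theta|\le e^{\gamma n/4}$, then
\[
\E\Big[1_\cG\sup_\lambda\big|\E[\chi(\langle\Theta,S\rangle+\lambda(B))\mid L']\big|\Big]\le Ce^{-c_1n}.
\]
The supremum is over real linear functionals $\lambda$. The constants do not depend on $\Delta$, $\cG$ or $\Theta$.
\end{lemma}
\begin{proof}
We decouple as in \cite{Got,CTV}. Split $J^c$ into two halves $I_1,I_2$, and write $B=\E B+B_1+B_2$, with $B_a$ supported on the block rows in $I_a$. The only term of the phase which involves both $B_1$ and $B_2$ is $-2\tr(B_1^TGB_2\Theta)$. By Cauchy--Schwarz, the square of the supremum is at most
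\begin{equation}\label{eq:CS}
\E_{\bar B}\big|\E_{B_1}\chi(2\tr(B_1^TG\bar B\Theta))\big|.
\end{equation}
Here $\bar B$ is the difference of two independent matrices distributed as $B_2$. We take it independent of $L$.

Choose a block column $\theta$ of $\Theta$ with $\|\theta\|\ge|\Theta|/2$, and let $s\in J$ be its index. Put $u=2n^{-1/2}G\bar B\theta$, extended by zero to a vector in $\fM^n$. The inner expectation in \eqref{eq:CS} factors over the two block columns of $B_1$. The factor for $s$ is $\E\chi(\sum_{j\in I_1}\tr(u_jA(\zeta_{sj})))$. Also
\[
Lu\in\R\bar B\theta+\fA^{J\cup J'},
\]
and this subspace is independent of $L$. By Corollary \ref{cor:fourier}, it suffices to show that $c\sqrt n\le\|u\|\le e^{\gamma n}$ on the intersection of $\cG$ with a likely event. The upper bound follows from $\E\|\bar B\|^2\le C$.

For $j\in I_2\setminus J'$ we have $(Lu)_j=2n^{-1/2}(\bar B\theta)_j$, and the right sides are independent. Arrange these indices in disjoint pairs. Since $|\Theta|\ge n$, Lemma \ref{lem:smallball}(a) and Chernoff's bound make it likely that the two values differ by at least $c$ in at least $cn$ pairs. On the other hand, on the event of Lemma \ref{lem:weak}, all but $C\beta n$ of the $(Lu)_j$ lie within $CT\|u\|/\sqrt n$ of one point, namely the contribution of the terms $\mu_i\one\one^T$. Taking $\beta$ small gives $\|u\|\ge c\sqrt n$.
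\end{proof}

\begin{proposition}\label{prop:corner}
Suppose that $\cH_n$ contains an invertible matrix. For $|J|=2$ and $\epsilon>0$,
\[
\Pr\big(L\text{ is singular, or }|(L^{-1})_{JJ}|\ge1/\epsilon\big)\le Cn\epsilon+Ce^{-cn}.
\]
\end{proposition}
\begin{proof}
We may assume $\epsilon\le1$. Let $\Lambda=e^{\gamma_1n}$ with $\gamma_1$ small. All exponents of $\Lambda$ below depend only on $d$.

Let $\cG$ be the event that $(L',J')$ satisfies the two norm hypotheses of Lemma \ref{lem:corner}, and let $\cG'$ be the same event for $(L,J)$. Both are likely by Lemma \ref{lem:tall}. On $\cG$, Lemmas \ref{lem:algebra}(c) and \ref{lem:corner} provide $\Delta$ with $\|\Delta\|\le1$ and $\|G\|\le\Lambda^C$. We may choose $\Delta$ measurably, from a countable dense set.

Put $\ell=E^TGB$, and consider
\[
\widehat L=\begin{pmatrix}G^{-1}&-E\Delta&B\\-E^T&I&0\\B^T&0&D\end{pmatrix},\qquad
\mathcal S=\begin{pmatrix}I-E^TGE\Delta&\ell\\ \ell^T\Delta&S\end{pmatrix}.
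\]
Eliminating the middle block of $\widehat L$ gives $L$, and eliminating the first block gives $\mathcal S$. Hence
\begin{equation}\label{eq:schur}
\det\mathcal S=\det G\det L,\qquad\|\mathcal S^{-1}\|\le\|\widehat L^{-1}\|\le C(1+\|L^{-1}\|).
\end{equation}
Given $L'$, the function $q(S,\ell)=\det\mathcal S$ is a polynomial on $\cH_2\times\R^{2d\times2d}$. It has degree at most $4d$ and coefficients at most $\Lambda^C$.

Adding $\Gamma\in\cH_2$ to $D$ adds $\Gamma$ to $S$ and leaves $\ell$ unchanged. This has two consequences. First, when $L$ is invertible we have $(L^{-1})_{JJ}\in\cH_2$, and so $\nabla_Sq=q\cdot(L^{-1})_{JJ}$. Thus the event in the proposition is $|q|\le\epsilon|\nabla_Sq|$. Second, on $\cG\cap\cG'$, Lemma \ref{lem:corner} and \eqref{eq:schur} give
\begin{equation}\label{eq:nonzero}
\sup_{\|\Gamma\|\le1}|q(S+\Gamma,\ell)|\ge\Lambda^{-C_0}.
\end{equation}

On $\cG\cap\cG'$, the pair $(S,\ell)$ lies in a fixed ball of radius $\Lambda^C$. Choose a function $F(S,\ell)\in[0,1]$, depending on $L'$, which equals $1$ on the part of this ball where $|q|\le\epsilon|\nabla_Sq|$, and which vanishes unless
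\[
|q|\le\epsilon|\nabla_Sq|+\Lambda^{-C_0-1}.
\]
We can take $F$ to be $\Lambda^{C_1}$-Lipschitz and supported in the ball of radius $\Lambda^{C_1}$. Let $\psi$ be an even Schwartz function on $\cH_2$ with $\widehat\psi=1$ on the unit ball, and set
\[
F^\psi(S,\ell)=\int F(S+\Gamma/n,\ell)\,\psi(\Gamma)\,d\Gamma .
\]
By convolving $F$ with a rescaled Schwartz kernel, we obtain $F_1$ with $\|F-F_1\|_\infty\le C/\Lambda$, such that $\widehat F_1$ is bounded by $\Lambda^C$ and supported in the ball of radius $\Lambda^{C_1+1}$. The Fourier transform of $F_1-F_1^\psi$ vanishes unless the frequency $\Theta$ dual to $S$ has $|\Theta|\ge n$. Since $\ell$ is linear in $B$, Fourier inversion and Lemma \ref{lem:decouple} give
\[
\big|\E[1_\cG(F-F^\psi)(S,\ell)]\big|\le C/\Lambda+C\Lambda^Ce^{-c_1n}.
\]
This is exponentially small if $\gamma_1$ is small enough.

It remains to bound $F^\psi$, which is always $O(1)$. On $\cG\cap\cG'$, put $q_*(\Gamma)=q(S+\Gamma/n,\ell)$. By \eqref{eq:nonzero}, $\sup_{|\Gamma|\le1}|q_*|\ge cn^{-4d}\Lambda^{-C_0}$. The integrand of $F^\psi$ vanishes unless $|q_*|\le2n\epsilon|\nabla q_*|$ or $|q_*|\le2\Lambda^{-C_0-1}$. So Lemma \ref{lem:poly} gives $|F^\psi(S,\ell)|\le Cn\epsilon+Cn\Lambda^{-1/(4d)}$.
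\end{proof}

\subsection{Proof of Theorem \ref{thm:balanced}}

By Proposition \ref{prop:corner}, it is likely that $R=L^{-1}$ exists. Let $r_s^2=\sum_t|R_{ts}|^2$. The vector $v=(R_{ts}O)_t\in\fA^n$ satisfies $Lv\in\fM^{\{s\}}$. By Theorem \ref{thm:structure}, it is likely that these $n$ vectors are all spread. Then, for each $s$,
\begin{equation}\label{eq:column}
|R_{ts}|\ge cr_s/\sqrt n\quad\text{for all but $\tau n$ indices $t$.}
\end{equation}
Give the index $s$ weight $r_s^2$. By Markov's inequality, for all but $2\tau n$ indices $t$, the indices $s$ for which $|R_{ts}|\ge cr_s/\sqrt n$ carry at least half of the total weight. Since $R$ is symmetric,
\begin{equation}\label{eq:most}
r_t\ge c\|R\|/\sqrt n\quad\text{for all but $2\tau n$ indices $t$.}
\end{equation}
By \eqref{eq:column} and \eqref{eq:most}, at least half of the pairs $J$ have $|R_{JJ}|\ge c\|R\|/n$. Apply Proposition \ref{prop:corner} with $\epsilon=n\eta/c$, and then Markov's inequality to the number of such pairs. \qed

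\subsection{Proof of Theorem \ref{thm:pencil}(b)}

Here the real and imaginary parts of the $X_a$ are real matrices $Z_l$ such that the vectors $\xi_{jk}=\sqrt n\,(Z_l(j,k)-\E Z_l(j,k))_l$ are i.i.d.\ over all $(j,k)$, with invertible covariance. The symmetric and skew-symmetric parts of $Z_l$ have the same coefficient $A_l'$ before the doubling \eqref{eq:double}. So $\fM$ contains $B_l=\left(\begin{smallmatrix}0&A_l'\\0&0\end{smallmatrix}\right)$, and $\fA$ contains the range projection $f=\left(\begin{smallmatrix}I&0\\0&0\end{smallmatrix}\right)$ of $\sum B_lB_l^T$. All elements of $\fM$ are block off-diagonal. In particular $fO+(fO)^T\in\cH_1$ is invertible, and the preceding subsection applies for every $n$. By \eqref{eq:most}, it suffices to prove that
\[
\Pr(L\text{ is invertible and }r_s\ge\sqrt n/\epsilon)\le C\epsilon+Ce^{-cn}.
\]
We bound the norm of $u^0=(R_{ts}f)_t$. The vector $(R_{ts}(I-f))_t$ is handled in the same way, using the columns of the $Z_l$ in place of the rows.

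For $u\in(\fM f)^n$, the block $(Lu)_j\in f\fA f$ involves only the $j$th rows of the $Z_l$. Condition on all rows except the $s$th. Choose $u\in(\fM f)^n$ with $\sum u_j^Tu_j=f$ and $(Lu)_j=0$ for $j\ne s$. Such a $u$ exists if $L$ is invertible, by normalizing $u^0$. In that case $u=u^0(Lu)_s$, and so $\|u^0\|=|(Lu)_s^{-1}|$, with the inverse taken in $f\fA f$. The random part of $\sqrt n(Lu)_s$ is $\sum_jB(\xi_{sj})u_j$, where $B(t)=\sum t_lB_l$.

Choose $T$ so that $|\xi_{sj}|\le T$ has probability at least $3/4$ and the corresponding conditional law has invertible covariance. Condition on the set of $j$ where this holds, and on the other $\xi_{sj}$. It is likely that this set has at least $n/2$ elements. Splitting it in half, we get $\sqrt n(Lu)_s=z_0+W_1+W_2$, with $W_1,W_2$ independent and centered. Hoeffding's inequality gives $\Pr(|W_a|\ge t)\le Ce^{-ct^2}$.

Let $h$ be the lazy version of the conditional law, and let $\theta\in f\fA f$. Then $\|u\theta^TB(h)\|=|\theta^TB(h)|\ge c|\theta|$ with probability at least $c$. As in Corollary \ref{cor:fourier}, it is therefore likely that $u$ satisfies
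\[
|\phi_{W_a}(\theta)|\le\exp(-c\min(|\theta|^2,n))\quad\text{for }|\theta|\le e^{cn}.
\]
Let $q=\dim f\fA f$. We may assume $\epsilon\ge e^{-c'n}$ with $c'$ small, and then \eqref{eq:esseen} gives $\sup_z\Pr(|W_a-z|\le\epsilon)\le C\epsilon^q$. If $W_1+W_2$ is near $z$, one summand has norm at least about $|z|/2$. So, for $\epsilon\le1$,
\[
\Pr(|W_1+W_2-z|\le\epsilon)\le C\epsilon^qe^{-c|z|^2}.
\]
Integrating over $z$ gives
\[
\Pr\big(\smin(z_0+W_1+W_2)\le\epsilon\big)\le C\int_{\smin(z_0+z)\le2\epsilon}e^{-c|z|^2}dz\le C\epsilon .
\]
The last step is Lemma \ref{lem:poly} for the determinant on $f\fA f$, whose gradient at $x$ is $\det(x)x^{-T}$. \qed

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

By adding the constant vectors to $\cB$, we may assume that all $\mu_i=0$. By enlarging $\cB$ again, we may assume that $\cB\fA\subset\cB$. Let $p=\dim\fA=\dim\fM$. We identify $\fA$ isometrically with $\R^p$, so that it makes sense to speak of integer vectors in $\fA^n$.

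\subsection{Eliminating vectors which are not spread}

The next proposition rests on the strict inequality in Lemma \ref{lem:algebra}(a). A gain of dimension of this kind was used for Gaussian pencils in \cite{Han1}.

\begin{proposition}\label{prop:spread}
For every $\tau>0$ there is $\delta>0$ such that the following event is likely, uniformly in a fixed $b\in\fM^n$. Every unit vector $v\in\fA^n$ with $\|Lv-b\|\le\delta$ is spread.
\end{proposition}

In the next lemma, $A_i$ acts by left multiplication from $\fA$ to $\fM$, and $\iota\in\fA$ is the identity matrix. Thus $\langle\iota,x\rangle=\tr x$.

\begin{lemma}\label{lem:det}
Let $\rho\ge I$ be a symmetric operator on $\fA$. Put $\rho_1=(\rho^{-1}+\iota\otimes\iota)^{-1}$ and $\Sigma=I+\sum_{i\ge1}A_i\rho A_i^T$. Then
\[
\det(\Sigma+A_0\rho A_0^T)\ge c\det\rho,\qquad\det(\Sigma+A_0\rho_1A_0^T)\ge c\|\rho\|\det\rho_1 .
\]
\end{lemma}
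\begin{proof}
Let $\cT(\rho)=\sum_{i\ge0}A_i\rho A_i^T$, and set $\lambda_{p+1}=0$. By Lemma \ref{lem:algebra}(a) and compactness, every orthogonal projection $\Pi$ of rank $j\ge1$ satisfies
\[
\lambda_j(\cT\Pi)\ge c,\qquad\lambda_{j+1}(\cT\Pi)+|\Pi\iota|^2\ge c .
\]
The first bound gives $\lambda_j(\cT\rho)\ge c\lambda_j(\rho)$, which proves the first claim.

Now let $\Pi$ project onto the top $j$ eigenvectors of $\rho_1$. Then $\lambda_j(\rho_1)|\Pi\iota|^2\le\langle\iota,\rho_1\iota\rangle\le1$. Hence $1+\lambda_{j+1}(\cT\rho_1)\ge c\lambda_j(\rho_1)$ for $1\le j\le p$. The operator $\Sigma+A_0\rho_1A_0^T$ dominates $I+\cT\rho_1$, so the product of its $p-1$ smallest eigenvalues is at least $c\det\rho_1$. Its largest eigenvalue is at least $c\|\rho\|$, because $\sum_{i\ge1}A_i^TA_i$ is invertible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
We choose $\beta$ small, then $T$ from Lemma \ref{lem:weak}, and then $R$ large. We set $\delta=1/R$. The constants $C$ and $c_0$ do not depend on these choices, while $C_T$ may depend on $\beta$ and $T$.

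Suppose that $v$ is a counterexample and that the event of Lemma \ref{lem:weak} holds. Round $R\sqrt n\,v$ to a nearest integer vector $w$, and put $b'=R\sqrt n\,b$. Then $R\sqrt n/2\le\|w\|\le2R\sqrt n$. Also $|\tr w_j|\le C$ on a set $I_1$ of size at least $\tau n$.

Let $J_1=\{j:|w_j|>\sqrt n\}$, so that $|J_1|\le4R^2$. Write $w=w^1+w'$, where $w^1$ is the part supported on $J_1$. Put
\[
\rho=I+\frac1n\sum_{j\notin J_1}w_j\otimes w_j,\qquad z=b'-Lw^1,
\]
and define $\rho_1,\Sigma$ as in Lemma \ref{lem:det}. The vectors $w-R\sqrt n\,v$, $\rho^{-1/2}w'$ and $\Sigma^{-1/2}A_iw'$ ($i\ge1$) all have norm at most $\sqrt{pn}$. By Lemma \ref{lem:weak} and Markov's inequality, there is a set $I_0\subset J_1^c$ with $|I_0^c|\le C\beta n$ such that, for $j\in I_0$,
\begin{equation}\label{eq:three}
|(Lw-b')_j|\le CT,\qquad|\rho^{-1/2}w_j|\le T,\qquad|\Sigma^{-1/2}(A_0w_j-z_j)|\le CT .
\end{equation}
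For the last bound, note that $A_0w_j-z_j=(Lw-b')_j-\sum_{i\ge1}A_i(Y_iw')_j$.

\medskip\noindent\textbf{Case 1: $\|\rho\|\le R$. }Then $\|w'\|^2\le pRn$, and so $\|w^1\|\ge R\sqrt n/4$. By \eqref{eq:three}, $|z_j|\le CT\sqrt R$ on $I_0$. For fixed $w^1$, the $z_j$ with $j\notin J_1$ are independent. By Lemma \ref{lem:smallball}(a), each has $|z_j|>c_0R$ with probability at least $c_0$. For small $\beta$ and large $R$, Chernoff's bound makes this case exponentially unlikely. There are only $n^{O_R(1)}$ choices of $w^1$.

\medskip\noindent\textbf{Case 2: $\|\rho\|>R$. }There is a set $J_2\subset J_1^c$ with $|J_2|\le2\beta n$ and
\begin{equation}\label{eq:control}
\frac1n\sum_{k\in J_2}w_k\otimes w_k\ge\beta(\rho-I).
\end{equation}
Indeed, consider the weights $t\in[0,1]^{J_1^c}$ with $\sum t_k=\beta|J_1^c|$ and $\sum t_kw_k\otimes w_k=\beta n(\rho-I)$. They form a nonempty polytope. A vertex has at most $p^2+1$ fractional coordinates, and we take its support. Remove $J_2$ from $I_0$.

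Fix $I_0,I_1,J_1,J_2$, the operator $\rho$, and $w|_{I_0^c}$. There are at most $C^nR^{C\beta n}$ choices. Condition on the block rows and columns in $J_1$, which determines $z$. For $j\in I_0$, let $\rho_*=\rho_1$ if $j\in I_1$, and $\rho_*=\rho$ otherwise. By \eqref{eq:three}, $w_j$ lies in a fixed translate of the ellipsoid
\[
\{x:\langle x,(\rho_*^{-1}+A_0^T\Sigma^{-1}A_0)x\rangle\le CT^2\}.
\]
This quadratic form is at most $C|x|^2$, so the number of choices for $w_j$ is at most
\[
C_T\det(\rho_*^{-1}+A_0^T\Sigma^{-1}A_0)^{-1/2}=C_T\Big(\frac{\det\rho_*\det\Sigma}{\det(\Sigma+A_0\rho_*A_0^T)}\Big)^{1/2}.
\]
For each resulting $w$, use only the randomness of the $\zeta_{jk}$ with $j\in I_0$ and $k\in J_2$. The blocks $(Lw)_j$, $j\in I_0$, are then independent. By \eqref{eq:control} and Lemma \ref{lem:smallball}(b), each satisfies the first bound in \eqref{eq:three} with probability at most $C_T(\det\Sigma)^{-1/2}$.

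We have $|I_0\cap I_1|\ge\tau n/2$. By Lemma \ref{lem:det}, the total probability is at most $(C_TR^{C\beta-\tau/4})^n$. This is less than $e^{-n}$ for small $\beta$ and large $R$.
\end{proof}

\subsection{Splitting the lazy matrix into three pieces}

Let $m=\lceil3\tau n\rceil$. Let $H_1,H_2,H_3$ be independent block matrices, with block rows indexed by $[m]$ and block columns indexed by $[n]\setminus[m]$. Their blocks are i.i.d.\ with the law of $n^{-1/2}A(h)$. Put $H=H_1+H_2+H_3$.

Fix a set $F\subset[n]\setminus[m]$ with $|F|\ge n/2$. A tilde denotes restriction to the block columns in $F$. There is $c_*\in(0,1)$, independent of $\tau$, with $\E\tilde H_1\tilde H_1^T\ge c_*I$. Let $\kappa$ be the number of eigenvalues of $\tilde H\tilde H^T$ below $c_*$.

\begin{lemma}\label{lem:pieces}
If $\tau$ is small enough, the following holds for every $r\ge1$. The event $\kappa\ge r$ is covered by three events of probability at most $Ce^{-cnr}$, each of which depends on only two of $H_1,H_2,H_3$.
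\end{lemma}
\begin{proof}
We have $\tilde H\tilde H^T=\sum_{a<b}\Xi_{ab}$, where
\[
\Xi_{ab}=\tfrac12\tilde H_a\tilde H_a^T+\tfrac12\tilde H_b\tilde H_b^T+\tilde H_a\tilde H_b^T+\tilde H_b\tilde H_a^T,\qquad\E\Xi_{ab}\ge c_*I .
\]
If $\kappa\ge r$, some $dm\times r$ isometry $W$ has $\tr W^T\tilde H\tilde H^TW\le c_*r$. Hence, for some pair $a<b$,
\begin{equation}\label{eq:pair}
\sup_{\|W\|,\|W'\|\le1}\big|\tr W^T(\Xi_{ab}-\E\Xi_{ab})W'\big|\ge c_*r/2,
\end{equation}
the supremum being over $dm\times r$ matrices. These are the three events.

By bilinearity, we lose at most a factor $2$ by taking $W$ and $W'$ from a $1/4$-net of size $9^{dmr}$. Fix $W,W'$. By polarization, $\tr W^T\Xi_{ab}W'$ is a fixed linear combination of the squares of the functions
\[
\varphi=\|\tilde H_i^TW\pm\tilde H_j^TW'\|_{\rm HS},\qquad i,j\in\{a,b\}.
\]
Each $\varphi$ is a convex $Cn^{-1/2}$-Lipschitz function of independent bounded vectors, and $\E\varphi^2\le Cr$. By Talagrand's inequality \cite{Tal}, $\varphi$ deviates from its median by $t$ with probability at most $4e^{-cnt^2}$. So for any fixed $\epsilon>0$ we have $|\varphi^2-\E\varphi^2|\le\epsilon r$ outside an event of probability $Ce^{-c'nr}$, with $c'$ independent of $\tau$. Thus \eqref{eq:pair} has probability at most $C9^{2dmr}e^{-c'nr}$, which suffices for small $\tau$.
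\end{proof}

We now fix such a $\tau\le1/100$, and take $\delta$ from Proposition \ref{prop:spread}.

\subsection{Eliminating rich vectors}

Call $v\in\fA^n$ \emph{critical} if it is rich, $\|v\|\le e^{\gamma n}$, and the following holds for every $a\in\fA$ with $va\ne0$: the vector $va$ is spread, and it is poor if $\|va\|\le\|v\|/2$. This is a deterministic property.

\begin{proposition}\label{prop:rich}
Let $\alpha$ be small enough, and let $\gamma$ be small enough in terms of $\alpha$. For any fixed $b\in\fM^n$, the probability that some critical $v$ has $\|Lv-b\|\le1$ is at most $2e^{-n}$.
\end{proposition}
\begin{proof}
In this proof, $C$ and $c$ do not depend on $\alpha$ or $\gamma$. Let $\mathcal N$ be the set of integer vectors $w$ such that $\max_j|w_j-v_j/\alpha|\le\sqrt p$ for some critical $v$. For $w\in\mathcal N$ put
\[
\sigma=\Big(I+\frac1n\sum_jw_j^Tw_j\Big)^{1/2}\in\fA .
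\]
Then $c/\alpha\le|\sigma|\le Ce^{\gamma n}/\alpha$ and $\|w\sigma^{-1}\|^2\le dn$. Let $\mathsf R$ denote right multiplication by $\sigma$, and let $V$ be its determinant on $\fA$. Since $\fM=O\fA$, its determinant on $\fM$ is also $V$.

\medskip\noindent\textbf{Step 1: Rounding. }We use random rounding with weights, as in Livshyts \cite{Liv}. Let $t_j\ge1$ be the least power of two with $t_j^2\ge\sum_k|L_{jk}|^2$. Then $t_j^2\le C(1+a_j)(1+a_j')$, where $a_j=n^{-1}\sum_{k\ge j}|\zeta_{jk}|^2$ and $a_j'=n^{-1}\sum_{k<j}|\zeta_{jk}|^2$. The $a_j$ are independent, and so are the $a_j'$. By Cauchy--Schwarz, $\E\prod t_j\le C^n$. So $\prod t_j\le C^n$ outside an event of probability $e^{-n}$. There are at most $C^n$ such sequences $(t_j)$, and we fix one.

Suppose that $v$ is critical and $\|Lv-b\|\le1$. Round the coordinates of $v/\alpha$ to neighboring integers, independently and without bias. The result $w$ satisfies $\E|(L(w-v/\alpha))_j|^2\le Ct_j^2$. Hence some $w\in\mathcal N$ has
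\begin{equation}\label{eq:rounded}
\sum_jt_j^{-2}|(Lw-b/\alpha)_j|^2\le Cn .
\end{equation}

\noindent\textbf{Step 2: Passing to the lazy matrix. }This replacement follows \cite{CJMS1}. Fix $w=(x,y)$, where $x=w|_{[m]}$. Majorize the indicator of \eqref{eq:rounded} by a Gaussian and use Fourier inversion. The probability of \eqref{eq:rounded} is then at most
\[
C^n\prod_jt_j^p\int_{\fM^n}e^{-\pi\|\theta\|^2}\big|\E\chi(\langle\theta,Lw\rangle)\big|\,d\theta .
\]
The expectation factors over the $\zeta_{kj}$ with $k\le j$. Apply \eqref{eq:lazy} to the factors with $k\le m<j$, and bound the others by $1$. The result is the characteristic function of $(Hy,H^Tx)$. So the probability of \eqref{eq:rounded} is at most
\begin{equation}\label{eq:lazybound}
C^n\,\E\exp\big(-\pi\|H^Tx\|^2-\pi\|Hy\|^2\big).
\end{equation}

\noindent\textbf{Step 3: A small ball estimate for one piece. }We claim that for $w\in\mathcal N$ and $z\in\fM$,
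\begin{equation}\label{eq:onerow}
\E\exp\Big(-\pi\Big|z+n^{-1/2}\sum_{k\le m}A(h_k)^Tw_k\Big|^2\Big)\le C/V,
\end{equation}
where the $h_k$ are independent with the law of $h$. By \eqref{eq:lazy}, the left side is at most $\int_\fM e^{-\pi|\theta|^2-\Psi(\theta)}d\theta$, where
\[
\Psi(\theta)=\E_h\sum_{k\le m}\|\tr(w_ka)\|_\T^2,\qquad a=n^{-1/2}\theta^TA(h)^T\in\fA .
\]
Let $v$ be a critical vector associated with $w$. If $|\theta|\le c\alpha\sqrt n$, then $\|va/\alpha\|\le\|v\|/2$. So \eqref{eq:poor} applies to $va/\alpha$ on $[m]$. Exchanging $w$ and $v/\alpha$ costs a factor $2$ and an additive term $C|\theta|^2$. Together with \eqref{eq:nondeg}, which also holds for $A(h)^T$, this gives
\[
\Psi(\theta)\ge c\min\big(\|w\theta^T\|^2/n,\ \alpha^2n\big)-C|\theta|^2 .
\]
Here $\|w\theta^T\|^2/n=|\theta\sigma|^2-|\theta|^2$. Since $\Psi\ge0$, we may replace $\Psi$ by a small multiple of itself. The integrand is therefore at most
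\[
e^{-|\theta|^2}\big(e^{-c|\theta\sigma|^2}+e^{-c\alpha^2n}\big).
\]
This bound also holds, trivially, for $|\theta|>c\alpha\sqrt n$. The integral is at most $C/V+Ce^{-c\alpha^2n}$. As $V\le|\sigma|^p$, this proves \eqref{eq:onerow} for small $\gamma$.

\medskip\noindent\textbf{Step 4: Summing over most coordinates. }We now sum \eqref{eq:lazybound} over $\mathcal N$, in the spirit of the inversion of randomness in \cite{Tik,CJMS1}. Fix $\sigma$, and fix a set $I_1$ of $\lceil\tau n\rceil$ indices on which $\|\alpha\tr w_j\|_\T\le C\alpha$. Such a set exists because $v$ is rich. The matrix $\sigma$ is determined by the integer matrix $\sum w_j\otimes w_j$, so there are at most $C^n$ choices in total. Let $F=[n]\setminus([m]\cup I_1)$.

At a further cost of $C^n$, insert the weight $\exp(-\pi\|w\sigma^{-1}\|^2)$. Fix $H$ and $w|_{F^c}$. Then $Hy=\tilde Hw_F+z$ for a fixed $z$, and we sum over all integer vectors $w_F$. Since $\|\mathsf R^{-1}\|\le1$ and $\|\tilde H\|_{\rm HS}^2\le Cn$, Jensen's inequality on unit cubes bounds this sum by $C^n$ times the corresponding integral:
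\begin{align*}
\sum_{w_F}e^{-\pi\|w_F\sigma^{-1}\|^2-\pi\|\tilde Hw_F+z\|^2}
&\le C^n\det\nolimits_{\fA^F}(\mathsf R^{-2}+\tilde H^T\tilde H)^{-1/2}\\
&=C^nV^{|F|}\det\nolimits_{\fM^m}(I+\mathsf R^2\tilde H\tilde H^T)^{-1/2}.
\end{align*}
The operators $\mathsf R$ and $\tilde H\tilde H^T$ commute on $\fM^m$. On this space the latter has at most $d\kappa$ eigenvalues below $c_*$. So the sum is at most
\begin{equation}\label{eq:sumF}
C^nV^{|F|-m}|\sigma|^{d\kappa}.
\end{equation}

\noindent\textbf{Step 5: Averaging over $H$. }On each event of Lemma \ref{lem:pieces}, condition on the two pieces which determine it. Then apply \eqref{eq:onerow} to the $n-m$ independent block columns of the third piece. This gives
\begin{equation}\label{eq:average}
\E\big[e^{-\pi\|H^Tx\|^2}|\sigma|^{d\kappa}\big]\le(C/V)^{n-m}\Big(1+C\sum_{r\ge1}|\sigma|^{dr}e^{-cnr}\Big)\le C^nV^{m-n},
\end{equation}
provided that $\gamma$ is small.

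\medskip\noindent\textbf{Step 6: The gain from richness. }It remains to sum the weights $e^{-\pi|w_j\sigma^{-1}|^2}$ for $j\notin F$. For each such $j$, comparison with an integral bounds the sum by $CV$. For $j\in I_1$ it gives the better bound
\[
CV\Pr\big(\|\alpha\langle\mathbf g,\sigma\rangle\|_\T\le C\alpha\big),
\]
where $\mathbf g$ has density $e^{-\pi|\cdot|^2}$ on $\fA$. The Gaussian variable $\alpha\langle\mathbf g,\sigma\rangle$ has standard deviation $\alpha|\sigma|/\sqrt{2\pi}\ge c$. So this probability is at most $C\alpha$.

Combining this with \eqref{eq:sumF} and \eqref{eq:average}, the total probability is at most
\[
e^{-n}+C^nV^{|F|-m}\,V^{m-n}\,V^{n-|F|}\,\alpha^{\tau n}=e^{-n}+(C\alpha^\tau)^n .
\]
We choose $\alpha$ so that $C\alpha^\tau\le e^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
It is likely that $\|L\|\le e^{\gamma n}$. The ball of radius $e^{2\gamma n}$ in $\cB$ has a $\delta$-net of size at most $Ce^{2\gamma n\dim\cB}$. If $\gamma$ is small in terms of $k$, a union bound lets us apply Propositions \ref{prop:spread} and \ref{prop:rich} to every $b$ in this net. Thus it is likely that every nonzero vector in $\mathcal V=\{v\in\fA^n:Lv\in\cB\}$ is spread, and that none is critical.

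The space $\mathcal V$ is closed under right multiplication by $\fA$. If it contained a rich vector of norm at most $e^{\gamma n}$, then a rich vector of least norm in $\mathcal V$ would be critical. So it contains none.
\end{proof}

\end{document}
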